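# Quantitative rarity of scars in the stadium billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Husimi function of the normal derivative of a stadium eigenfunction is, on average over a unit spectral window, almost invariant under the bounce map for times of order $\log k$. Three bounds follow for every Bunimovich stadium. Of the $O(K)$ states with wave number in $[K,K+1]$, only $O(K^{1-c})$ keep a fixed weight close to a given unstable periodic orbit or to the whispering gallery limit. The quantum variance, on the boundary and in the domain, is $O(\log\log K/\log K)$. The scar intensity of every eigenstate, on any fixed periodic orbit that avoids the curvature jumps, is $O(1/\log k)$.

## I. Introduction

The stadium has been the standard testing ground for scars since the work of Heller [1]. Simonotti, Vergini and Saraceno [2] measured them on the boundary section, through the overlap of the normal derivative with wave packets placed on a periodic orbit. They found numerically that scars are rare, and that the strongest ones belong to the whispering gallery and bouncing ball families. They related this rarity to Shnirelman's theorem, which holds for the stadium both in the domain and on the boundary [3–6]. That theorem gives the exceptional states density zero, with no rate. Exceptional states do occur for almost every stadium [7], and almost every horizontally stretched stadium has true bouncing ball modes [8].

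Rates are known for uniformly hyperbolic systems. In the smooth case, Zelditch [9] and Schubert [10] bounded the quantum variance by $1/\log k$, and Anantharaman and Rivière [11] obtained a power saving for the number of exceptional states. The logarithmic variance bound also holds for the baker's map [12]. For the stadium, to our knowledge, rates have only been studied numerically and heuristically [13]. Propagation up to logarithmic times, on which the proofs just cited rest, is described as unknown for the stadium in [14]. There are three obstacles: the curvature jumps, the expansion per unit time is unbounded on grazing orbits, and correlations decay slowly.

In this paper we overcome these obstacles for every length of the straight sides, including the table of [2]. We obtain a rate in Shnirelman's theorem (Theorem 1). For observables of mean zero that vanish near the bouncing ball orbits, we show that at most $CK^{1-c\delta^2}$ states of a unit window deviate by $\delta$ (Theorem 2). This makes strong scars rare by a power of $K$. We also bound the scar intensity of [2] for each individual state (Theorem 3). The passage from classical to quantum fluctuations follows the strategy of [9–11]. The new ingredients are a moment bound for grazing orbits (Lemma 4) and a transport identity for logarithmic times (Proposition 3).

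Section II treats wave packets on the boundary and their transport over one bounce. Section III extends the transport to long times, proves the theorems and applies them to the families of periodic orbits. The last section lists what remains open.

## II. Wave Packets on the Boundary

The stadium $\Omega$, centred at the origin, is bounded by two unit semicircles and two straight sides of length $a>0$. These four *pieces* meet at four *junctions*. Let $\mathbf r(s)$ be the boundary parametrized by arc length, $\mathbf n$ the outward normal and $\kappa\in\{0,1\}$ the curvature. Note that $\mathbf r\cdot\mathbf n\ge1$.

The Birkhoff section $M$ has coordinates $z=(q,p)$, $|p|<1$. The bounce map $T$ preserves the area $dz=dq\,dp$. We write $\omega(z)$ for the outgoing direction and $\rho(z)=\sqrt{1-p^2}$ for the normal momentum.

Let $\Psi_\nu$ be any orthonormal basis of Dirichlet eigenfunctions, with wave numbers $k_\nu$. Put
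$$\phi_\nu=k_\nu^{-1}\partial_{\mathbf n}\Psi_\nu,\qquad (\phi,h)=\oint\phi\,\bar h\,ds,\qquad W=\{\nu:K\le k_\nu\le K+1\}.$$
When dealing with one state of $W$ we drop the index $\nu$.

Throughout, $K$ is large. The letters $C,c,\eta$ denote positive constants independent of $K$ and $\nu$. We set $\Lambda=K^\varepsilon$ and use the following terms.

- A quantity is *moderate* if it is $O(\Lambda^{C'})$ with $C'$ an absolute number. We write $X\lesssim Y$ if $X/Y$ is moderate.
- A quantity is *negligible* if it decays faster than every power of $K$.
- A point $z$ is *regular* if $\rho(z)\ge1/\Lambda$ and $q$ is at distance at least $1/\Lambda$ from the junctions.

Only finitely many exponents $C'$ occur. We fix $\varepsilon>0$ so small that every moderate quantity below is $O(K^{1/100})$.

### A. The Husimi Function and the Scar Intensity

For $\operatorname{Re}b>0$, let $g^b_z$ be the periodization in $s$ of
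$$\Big(\frac{k\operatorname{Re}b}{\pi}\Big)^{1/4}\exp\Big(ikp(s-q)-\frac{kb}{2}(s-q)^2\Big).$$
The Husimi function is
$$H(z)=\frac{k}{2\pi}|(\phi,g_z^1)|^2,\qquad p\in\mathbb R .$$
Its marginals are the position and momentum distributions of $\phi$, convolved with Gaussians of width $k^{-1/2}$. We compare the quantum and classical averages
$$\langle F\rangle_\nu=\int_MF\,H_\nu\,dz,\qquad \langle F\rangle=\frac{2}{\pi|\Omega|}\int_MF\rho\,dz .$$

For a periodic orbit $\gamma=\{z_j\}$, the scar function of [2] is $u=\sum_je^{if_j}g^{b_0}_{z_j}$, with a fixed $b_0>0$ and semiclassical phases $f_j$. In our normalization the scar intensity is
$$S(\nu,\gamma)=\frac{\big|\oint(\mathbf r\cdot\mathbf n)\,\phi_\nu\bar u\,ds\big|^2}{2\oint(\mathbf r\cdot\mathbf n)\,|u|^2\,ds}.\tag{1}$$

We use two exact identities. If $u\in H^2\cap H_0^1(\Omega)$ and $(\Delta+k^2)u=f$, Rellich's identity reads
$$\oint(\mathbf r\cdot\mathbf n)|\partial_{\mathbf n}u|^2ds=2k^2\|u\|^2+2\operatorname{Re}\int_\Omega f\,\mathbf r\cdot\nabla\bar u .\tag{2}$$
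Hence $\oint(\mathbf r\cdot\mathbf n)|\phi|^2=2$, so $c\le\|\phi\|^2\le2$ and $\langle1\rangle_\nu\le2$. Green's theorem gives
$$(\phi,v)=0\quad\text{whenever }(\Delta+k^2)v=0\text{ near }\overline\Omega.\tag{3}$$

Put $G_*=\mathbf r\cdot\mathbf n/2$, so that $\langle G_*\rangle=1$.

**Lemma 1.** *For $|p|\le2$ we have $\sum_WH_\nu(z)\le CK$. Moreover,*
$$\#W\le CK,\qquad \sum_W|\langle G_*\rangle_\nu-1|\le CK^{1-\eta}.$$

*Proof.* Apply (2), with $k=K$, to $u=\sum_Wx_\nu\Psi_\nu/k_\nu$. Each of $K\|u\|$, $\|\nabla u\|$ and $\|f\|$ is at most $2\|x\|_{\ell^2}$. So $\|\sum x_\nu\phi_\nu\|\le C\|x\|_{\ell^2}$, which is the quasi-orthogonality bound of [15]. By duality, $\sum_W|(\phi_\nu,h)|^2\le C\|h\|^2$. If $h$ depends on $k$, writing $h_{k_\nu}=h_K+\int_K^{k_\nu}\partial_kh_k\,dk$ gives
$$\sum_W|(\phi_\nu,h_{k_\nu})|^2\le C\sup_{K\le k\le K+1}\big(\|h_k\|^2+\|\partial_kh_k\|^2\big).\tag{4}$$
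The choice $h_k=g^1_z$ proves the first claim.

Next we bound the evanescent part of $\phi$. For $\lambda=k,2k,4k,\dots$ choose smooth real cutoffs $m_\lambda(\xi)$, supported where $|\xi|\asymp\lambda$ and $|\xi|\ge k(1+\frac1{2\Lambda})$. Take their sum equal to $1$ on $|\xi|\ge k(1+\frac1\Lambda)$, with each derivative costing $O(\Lambda/\lambda)$.

Use Cartesian coordinates centred at $\mathbf r(q)$, with $X$ tangent and $\Omega\subset\{Y\ge0\}$. The function
$$v(X,Y)=\frac1{2\pi}\int m_\lambda(\xi)\,e^{i\xi X-Y\sqrt{\xi^2-k^2}}\,d\xi$$
solves the Helmholtz equation. For $Y\ge0$, integration by parts gives
$$\lambda|v|+|\nabla v|\lesssim\lambda^2(1+\lambda|X|+\lambda Y)^{-4}.$$
Since $\mathbf r(q+\sigma)=(\sigma,0)+O(\sigma^2)$, also across junctions,
$$|v(\mathbf r(q+\sigma))-v(\sigma,0)|\lesssim(1+\lambda|\sigma|)^{-2},\qquad |\sigma|\le|\partial\Omega|/2 .$$
The pairing of $\phi$ with $v(s-q,0)$ is $(m_\lambda(D)\phi)(q)$, where $D=-i\partial_s$. So (3) and Young's inequality give $\|m_\lambda(D)\phi\|\lesssim1/\lambda$.

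Summing over $\lambda$, we find that $H$ has mass $O(1/k)$ in $|p|>1+2/\Lambda$. Each state therefore has mass at least $c$ in $|p|\le2$, and the first claim gives $\#W\le CK$. Finally, the integral of $G_*H$ over the whole cylinder is $1+O(k^{-1/2})$. The strips $1\le|p|\le1+2/\Lambda$ carry mass $O(K/\Lambda)$ after summing over $W$. ∎

### B. Transport over One Bounce

Let $z_-=z$ and $z_+=Tz$, with normal momenta $\rho_\pm\ge1/\Lambda$. Take Cartesian coordinates with the origin on the chord joining them and the $X$ axis along $\omega(z)$. For $\operatorname{Re}\beta\ge1/\Lambda$ and $|\beta|\le\Lambda$, consider the beam
$$v=\Big(\frac{k\operatorname{Re}\beta}{\pi}\Big)^{1/4}\Big(\frac k{2\pi}\Big)^{1/2}\int_{\mathbb R}e^{ik(X\cos\alpha+Y\sin\alpha)-k\beta\alpha^2/2}\,d\alpha .\tag{5}$$
It is an exact solution of the Helmholtz equation. Let $I_\pm$ be the boundary intervals of radius $\ell=\Lambda^4k^{-1/2}$ about the two ends of the chord.

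**Lemma 2.** *On the boundary, $v$ is negligible outside $I_-\cup I_+$. If $z_\pm$ is regular, then on $I_\pm$, for some real $\theta_\pm$,*
$$\big|v-e^{i\theta_\pm}\rho_\pm^{-1/2}g_{z_\pm}^{b_\pm}\big|\lesssim k^{-1/4},\qquad b_\pm=\frac{\rho_\pm^2}{\beta+iX_\pm}\pm i\kappa_\pm\rho_\pm .$$
*If both ends are regular, $DT$ maps the complex line $\delta p=ib_-\delta q$ to the line $\delta p=ib_+\delta q$.*

*Proof.* Replacing $\cos\alpha$ by $1-\alpha^2/2$ and $\sin\alpha$ by $\alpha$ turns (5) into
$$v_0=\Big(\frac{k\operatorname{Re}\beta}{\pi}\Big)^{1/4}(\beta+iX)^{-1/2}\exp\Big(ikX-\frac{kY^2}{2(\beta+iX)}\Big).$$
The phase changes by at most $k(|X|\alpha^4+|Y||\alpha|^3)$. Hence $|v-v_0|\lesssim k^{-3/4}(1+\sqrt k|Y|)$ on $\overline\Omega$.

Now shift the contour in (5) by $i\Lambda^{-2}k^{-1/2}\operatorname{sgn}Y$. With $t=\sqrt k\operatorname{Re}\alpha$, the real part of the exponent is at most $-\sqrt k|Y|/\Lambda^2+C|t|/\Lambda-t^2/(2\Lambda)+C$. Therefore
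$$|v|+|\partial_kv|+k^{-1}|\nabla v|\lesssim k^{1/4}e^{-\sqrt k|Y|/\Lambda^2}.\tag{6}$$
For fixed $\beta$, this holds with $\Lambda$ replaced by a constant.

By convexity, $|Y|$ first increases and then decreases along each boundary arc between the two ends. At the ends $|dY/ds|=\rho_\pm$, and everywhere $|d^2Y/ds^2|\le1$. So $|Y|\ge\ell/(2\Lambda)$ outside $I_-\cup I_+$, and (6) gives the first claim.

Near a regular end the boundary is smooth. With $\sigma=s-q_\pm$,
$$X=X_\pm+p_\pm\sigma\mp\tfrac12\kappa_\pm\rho_\pm\sigma^2+O(|\sigma|^3),\qquad Y^2=\rho_\pm^2\sigma^2+O(|\sigma|^3).$$
Insert this in $v_0$. The error in the exponent is $\lesssim k\ell^3\lesssim k^{-1/2}$. The stated amplitude follows from $\operatorname{Re}b_\pm=\rho_\pm^2\operatorname{Re}\beta/|\beta+iX_\pm|^2$.

For the last claim, consider the complex variation of the chord given by $\delta Y=(X-i\beta)\delta\alpha$. At either end,
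$$\delta Y=\frac{dY}{ds}\delta q,\qquad \delta p=\frac{dY}{ds}\delta\alpha\mp\kappa_\pm\rho_\pm\delta q=ib_\pm\delta q.\qquad∎$$

If both ends are regular, (3) and Lemma 2 give
$$\Big|\rho_-^{-1/2}|(\phi,g^{b_-}_{z_-})|-\rho_+^{-1/2}|(\phi,g^{b_+}_{z_+})|\Big|\lesssim k^{-1/2}\|\phi\|_{L^2(I_-\cup I_+)}+k^{-2}.\tag{7}$$
The next lemma removes the dependence on the shape of the packets.

**Lemma 3.** *Let $f$ be supported on regular points, with moderate supremum and Lipschitz constant. Suppose that $|b(z)|$, $1/\operatorname{Re}b(z)$ and the Lipschitz constant of $b$ are moderate on its support. Then*
$$\Big|\frac k{2\pi}\int f\,|(\phi,g_z^{b(z)})|^2dz-\int fH\,dz\Big|\lesssim k^{-1/2}.$$

*Proof.* Cut the boundary at a junction and regard $\phi$ as an element of $L^2(\mathbb R)$. The error is negligible. Extend $b$ to $\mathbb R^2$ with moderate bounds.

With $\hbar=1/k$, the operator $\frac k{2\pi}\int f\,|g_z^{b(z)}\rangle\langle g_z^{b(z)}|\,dz$ has Weyl symbol
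$$\sigma_b(y)=k\int f(z)\,\Gamma_{b(z)}\big(\sqrt k(y-z)\big)dz,$$
where
$$\Gamma_b(x,\xi)=\frac1\pi\exp\Big(-x^2\operatorname{Re}b-\frac{(\xi+x\operatorname{Im}b)^2}{\operatorname{Re}b}\Big).$$
Differentiate $j$ times under the integral, and then replace $f(z),b(z)$ by $f(y),b(y)$. This costs $\lesssim k^{(j-1)/2}$. What remains is $f(y)$ if $j=0$ and zero otherwise, whatever $b$ is. Thus $|\partial^j(\sigma_b-\sigma_1)|\lesssim k^{(j-1)/2}$. After rescaling by $\sqrt k$, the Calderón–Vaillancourt theorem [16] bounds the operator norm by finitely many of these derivatives. ∎

**Proposition 1.** *Let $f$ have moderate supremum and Lipschitz constant, and let $z$ and $Tz$ be regular on its support. Then*
$$\Big|\int f\,\frac H\rho\,dz-\int(f\circ T^{-1})\,\frac H\rho\,dz\Big|\lesssim k^{-1/4}.$$

*Proof.* Use (7) with $\beta=1$ and $X_-=0$, and call its right side $E(z)$. Since $T$ preserves area, $k\int E^2dz\lesssim\ell\lesssim k^{-1/2}$.

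Square the two amplitudes in (7) and integrate against $kf/2\pi$. By the Cauchy–Schwarz inequality, the two results differ by $\lesssim k^{-1/4}$. Apply Lemma 3 to $f/\rho$ with $b_-$ and, after the change of variables $z\mapsto Tz$, to $(f\circ T^{-1})/\rho$ with $b_+$. Its hypotheses hold because $DT^{\pm1}$ is moderate between regular points. ∎

### C. Extension to the Domain

Let $A(x,\xi)$ be smooth, with all derivatives bounded and with $x$-support compact in $\Omega$. Let $A_\nu$ be the expectation in $\Psi_\nu$ of its Weyl quantization, with $\hbar=1/k_\nu$. For $A=A(x)$ this is $\int A|\Psi_\nu|^2$. Define
$$F_A(z)=\frac1{4\rho}\int_0^\infty A(\mathbf r(q)+t\omega,\omega)\,dt .$$
Chords that meet the support of $A$ have $\rho\ge c$ at both ends, so $F_A$ is Lipschitz. Since $dx\,d\omega=dt\,dz$, the number $\langle F_A\rangle$ is the Liouville average of $A$. The following is a quantitative form of the relation found in [6].

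**Proposition 2.** $\sum_W|A_\nu-\langle F_A\rangle_\nu|\le CK^{1-\eta}$.

*Proof.* Let $\psi_{x,\xi}(y)=(k/\pi)^{1/2}e^{ik\xi\cdot(y-x)-k|y-x|^2/2}$. Comparing the Weyl and anti-Wick quantizations [16],
$$A_\nu=\Big(\frac k{2\pi}\Big)^2\int A\,|(\Psi,\psi_{x,\xi})_\Omega|^2dx\,d\xi+O(1/k).$$
Write $\xi=(1+\sigma)\omega$. For an interior cutoff $\chi_0$ we have $\|(\Delta+k^2)\chi_0\Psi\|\le Ck$. So the region $|\sigma|>\Lambda k^{-1/2}$ contributes $O(1/k)$.

For the remaining $\sigma$, take the beam (5) with $\beta=1$ and origin $x=\mathbf r(q)+t\omega$. Put $\chi(X)=\int_X^\infty e^{ik\sigma u-ku^2/2}du$. Comparing $v$ and $\partial_Xv$ with $v_0$ and $ikv_0$, as in Lemma 2, gives
$$(\Delta+k^2)(\chi v)=2\chi'\partial_Xv+\chi''v=-2ik(\pi/k)^{1/4}(\psi_{x,\xi}+e).$$
Here $|e|\lesssim1$ within distance $\ell$ of $x$, and $e$ is negligible elsewhere. Consequently
$$k^2\int|(\Psi,e)_\Omega|^2dx\,d\omega\,d\sigma\lesssim k^2\ell^4k^{-1/2}\lesssim k^{-1/2}.$$

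Let $h_{z,t}$ be the restriction of $v$ to the part $X<0$ of the boundary. On the boundary, $\chi v=(2\pi/k)^{1/2}e^{-k\sigma^2/2}h_{z,t}$ up to a negligible term. Green's theorem then gives, up to a negligible term,
$$|(\Psi,\psi_{x,\xi}+e)_\Omega|^2=\tfrac12(\pi/k)^{1/2}e^{-k\sigma^2}|(\phi,h_{z,t})|^2 .$$
Integrating over $\sigma$,
$$\Big|A_\nu-\frac k{8\pi}\iint A(\mathbf r(q)+t\omega,\omega)\,|(\phi,h_{z,t})|^2dz\,dt\Big|\lesssim k^{-1/4}.$$

Insert a cutoff in $q$ that vanishes within $1/\Lambda$ of the junctions and equals $1$ beyond $2/\Lambda$. For each $t$, Lemmas 2 and 3 replace $\frac k{2\pi}|(\phi,h_{z,t})|^2$ by $H/\rho$ in the cut-off integral, with error $\lesssim k^{-1/4}$. By (6), $\|h_{z,t}\|+\|\partial_kh_{z,t}\|\le C$. So by (4) and Lemma 1 the parts removed by the cutoff contribute $O(K/\Lambda)$ to the sum over $W$. ∎

## III. The Bunimovich Stadium

We describe orbits by the pieces they visit, ignoring the null set of orbits that hit a junction. A *run* is a maximal string of consecutive bounces on one piece. A run on a straight side has length $1$.

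In a run of length $m$ on an arc, the angle $\theta\in(0,\pi/2]$ with the tangent is constant, $\rho=\sin\theta$, and each bounce advances by $2\theta$. The full unit disk lies in $\Omega$, so maximality gives
$$2(m-1)\theta\le\pi\le2(m+1)\theta,\qquad\text{hence}\qquad \tfrac12\le m\rho\le\pi .\tag{8}$$
A string of $j+1$ consecutive straight bounces has $|p|/\rho\le a/(2j)$. It follows that the sum of $\rho$ over any two consecutive runs is at least $c$.

Let $\hat M$ be the set of first points of arc runs and $\hat T$ the first return map to $\hat M$. An *excursion* is an arc run together with the straight bounces that follow it. We use two published classical results.

**(C1)** For a Hölder function $f$ on $M$ with mean zero, $|\int f\,(f\circ T^j)\,dz|\le C/j$ [17]. Hence its average over $n$ consecutive iterates has mean square at most $C\log n/n$.

**(C2)** The map $\hat T$ is modelled by a Young tower with exponential tails [18–20], and such towers satisfy an exponential concentration inequality [21, Section 3]. Let $\hat f$ be bounded, of mean zero, and uniformly Hölder on each set of points of $\hat M$ whose excursions visit the same sequence of pieces. Such a function lifts to a Lipschitz function on the tower, so for all $l\ge1$ and $t>0$,
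$$\Big|\Big\{x\in\hat M:\Big|\sum_{i<l}\hat f(\hat T^ix)\Big|>t\Big\}\Big|\le Ce^{-ct^2/l}.\tag{9}$$

A run of length $m$ stretches by about $m^2$ in bounded time. We must therefore show that long runs rarely accumulate. Let $P_N(z)$ be the product of the lengths of $N$ consecutive runs, starting with the one that contains $z$.

**Lemma 4.** $\int_MP_N^{1/4}\,dz\le C^N$.

*Proof.* Start at a point of $\hat M$, and let $m_1,\dots,m_{N'}$ be the lengths of the arc runs among the first $N$ runs. Unfold the reflections at the straight sides. The $j$-th arc run then takes place on a unit circle with centre $O_j$. Let $J_j=\pm\cos\theta_j$ be its angular momentum about $O_j$. Let $\alpha_{j-1}$ and $\alpha_j$ be its incoming and outgoing direction angles, and put $\omega_j=(\cos\alpha_j,\sin\alpha_j)$. Then
$$\alpha_j=\alpha_{j-1}\pm2m_j\theta_j+2\pi e_j,\qquad J_{j+1}=J_j-(O_{j+1}-O_j)\wedge\omega_j,\tag{10}$$
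with integers $e_j$. The relevant derivatives are
$$\frac{\partial\alpha_j}{\partial J_j}=-\frac{2m_j}{\rho_j},\qquad \frac{\partial J_{j+1}}{\partial\alpha_j}=-d_j,\qquad d_j=(O_{j+1}-O_j)\cdot\omega_j .$$

The flight between two arc runs has length $\rho_j+d_j+\rho_{j+1}$. It is longer than both chords $2\rho_j$ and $2\rho_{j+1}$, so $d_j>0$. Given the sequence of pieces, we take $\alpha_j$ in a fixed interval of length $\pi$ on which $d_j>0$. Each $e_j$ then has boundedly many possible values. If $m_j$ exceeds a constant, the orbit leaves almost horizontally and reaches the opposite arc after at most one straight bounce. In that case $d_j\ge a/2$.

Fix the pieces, the run lengths, the signs and the integers $e_j$. Compare two orbits with these data and the same $\alpha_0$, ordered so that $\Delta J_1>0$. The mean value theorem and (8) give
$$\Delta\alpha_j=\Delta\alpha_{j-1}-D_j\Delta J_j,\qquad \Delta J_{j+1}=\Delta J_j-d_j^*\Delta\alpha_j .$$
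Here $D_j\ge2m_j^2/\pi$ and $d_j^*\ge0$, with $d_j^*\ge a/2$ for large $m_j$. By induction, $\Delta\alpha_j\le0$ and
$$\Delta J_{j+1}\ge(1+d_j^*D_j)\Delta J_j\ge cm_j^2\,\Delta J_j .$$
By (8), $\Delta J_{N'}\le Cm_{N'}^{-2}$. Therefore $\Delta J_1\le C^N\prod m_j^{-2}$.

Since $dz=d\alpha_0\,dJ_1$, the points with the given data have area at most $C^N\prod m_j^{-2}$. For given lengths there are at most $C^N$ choices of the other data. As $\sum m^{-3/2}$ converges, we obtain $\int_{\hat M}P_N^{1/2}dz\le C^N$.

Now let $m(z)$ be the length of the run containing $z\in M$. The function $P_N$ is constant along a run. On a straight side, either $P_N(z)=1$ or $P_N(z)\le P_N(T^iz)$ for some $i<N$ with $T^iz\in\hat M$. Hence $\int_MP_N^{1/2}m^{-1}dz\le C^N$. Also $\int_Mm\,dz\le\int_M(\pi/\rho)\,dz<\infty$. The Cauchy–Schwarz inequality finishes the proof. ∎

### A. Transport for Logarithmic Times

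We measure time with the clock $\tau_j(z)=\sum_{i=0}^j\rho(T^iz)$. By (8), a grazing run takes bounded time on this clock, however many bounces it has.

Put $n=\lfloor c_0\log K\rfloor$. An orbit segment with $\tau_j\le n+1$ meets at most $N=\lceil Cn\rceil$ runs. We fix $c_0>0$ so small that every factor $C^N$ in Lemma 4 and below is at most $\Lambda^{1/16}$.

We shall use two choices of weights, for $j\ge0$:
$$\text{(i)}\quad w_j=\mathbf 1_{j<n},\qquad\qquad\text{(ii)}\quad w_j=\min\{1,(n+1-\tau_j)_+\}.$$
For either choice define
$$S^+F=\sum_jw_j\cdot(\rho F)\circ T^j,\qquad S^-G=\sum_j(w_j\rho G)\circ T^{-j}.$$
In both cases $w_j\ne0$ implies $\tau_j\le n+1$, so $|S^\pm F|\le(n+1)\sup|F|$.

**Proposition 3.** *For Lipschitz $F,G$ and either choice of weights,*
$$\sum_W\big|\langle G\,S^+F\rangle_\nu-\langle F\,S^-G\rangle_\nu\big|\le CK^{1-\eta}.$$

*Proof.* Call a segment $(z,\dots,T^jz)$ *good* if:

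- it meets at most $N$ runs, and the product of their lengths is at most $\Lambda^{1/2}$;
- at each of its points, $\rho$ and the distance to the junctions are at least $2/\Lambda$.

The first condition allows at most $N\Lambda^{1/2}\le\Lambda$ points.

Let $\mathcal G$ be the set of $z$ such that every segment of clock length at most $n+1$ that starts or ends at $z$ is good. By Lemma 4 and time reversal, the first condition fails on an area $O(\Lambda^{1/16-1/8})$. By invariance of area, the second fails on a further area $O(N\Lambda^{-1/2})$. Thus
$$|M\setminus\mathcal G|\le C\Lambda^{-1/16}.\tag{11}$$

We next show that good segments are stable. Suppose the orbit of $y$ stays within $\Lambda^{-2}$ of a good segment. Then its points are regular and lie on the same pieces, and $\rho$ is reduced by at most a factor $2$.

Compute $DT^i(y)$ in the coordinates $(\alpha,J)$ of oriented lines. Straight reflections and changes of centre have bounded derivatives. The bounces in a run of length $m$ combine into one shear, of norm at most $1+8m^2$ by (8). Passing between $(q,p)$ and $(\alpha,J)$ costs $O(\Lambda)$ at each end. Hence $\|DT^i(y)\|\le C\Lambda^4$, and the inverse matrix obeys the same bound. By continuity along radii, every $y$ within $\Lambda^{-7}$ of the starting point does stay within $\Lambda^{-2}$ of the segment.

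Let $\mathcal G_j$ be the set of starting points of good segments of $j$ steps. Put
$$\zeta_j=\big(1-\Lambda^7\operatorname{dist}(\cdot,\mathcal G_j)\big)_+,\qquad f_j=\zeta_j\,w_j\,\rho G\cdot(\rho F)\circ T^j .$$
For $i<j\le\Lambda$, the function $f_j\circ T^{-i}$ satisfies the hypotheses of Proposition 1. Telescoping in $i$ and summing over $j$,
$$\Big|\sum_j\int f_j\,\frac H\rho\,dz-\sum_j\int(f_j\circ T^{-j})\frac H\rho\,dz\Big|\lesssim k^{-1/4}.$$
On $\mathcal G$, the two summed integrands are exactly $HG\,S^+F$ and $HF\,S^-G$. Off $\mathcal G$ they differ from these by at most $CnH$. Sum over $W$, using Lemma 1 and (11). ∎

### B. Distribution of the Eigenfunctions

**Theorem 1.** *For every stadium and every Lipschitz function $F$ on $M$,*
$$\sum_{K\le k_\nu\le K+1}\big|\langle F\rangle_\nu-\langle F\rangle\big|^2\le CK\,\frac{\log\log K}{\log K}.$$
*The same bound holds for the deviations of $A_\nu$ from the Liouville average of $A$.*

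*Proof.* Take the weights (i) and $G=G_*$. Then $S^+F/n$ and $S^-G_*/n$ are ordinary time averages of $\rho F$ and $\rho G_*$. Their means over $M$ are $\mu\langle F\rangle$ and $\mu$, where $\mu=\pi|\Omega|/(4|\partial\Omega|)$. Proposition 3 and Lemma 1 give
$$\mu\big(\langle F\rangle_\nu-\langle F\rangle\big)=\Big\langle G_*\Big(\frac{S^+F}n-\mu\langle F\rangle\Big)\Big\rangle_\nu-\Big\langle F\Big(\frac{S^-G_*}n-\mu\Big)\Big\rangle_\nu+e_\nu,$$
with $|e_\nu|\le C$ and $\sum_W|e_\nu|\le CK^{1-\eta}$.

For any function $U$, the Cauchy–Schwarz inequality and Lemma 1 give $\sum_W|\langle U\rangle_\nu|^2\le CK\int_M|U|^2dz$. By (C1), the first two terms therefore contribute $O(K\log n/n)$. The statement for $A_\nu$ follows from Proposition 2. ∎

By Weyl's law, the variance over all states with $k_\nu\le K$ is thus $O(\log\log K/\log K)$.

Let $B$ be the bouncing ball set, consisting of the points $(q,0)$ with $q$ on the closed straight sides. Away from $B$ the deviations have Gaussian tails.

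**Theorem 2.** *For every stadium, let $F$ be Lipschitz, vanish near $B$ and satisfy $\langle F\rangle=0$. There are $C,c>0$ such that, for all $0<\delta\le1$,*
$$\#\{\nu:K\le k_\nu\le K+1,\ |\langle F\rangle_\nu|\ge\delta\}\le CK^{1-c\delta^2}.$$
*The same holds for $A_\nu$ if $A$ has Liouville average zero and vanishes near the bouncing ball trajectories.*

*Proof.* We first prove the classical estimate, with the weights (ii),
$$|\{z\in M:|S^+F(z)|>tn\}|\le Ce^{-cnt^2}.\tag{12}$$

Let $\hat f(x)$ be the sum of $\rho F$ over the excursion that starts at $x\in\hat M$. Then $\int_{\hat M}\hat f=\int_M\rho F=0$. The sum of $\rho|F|$ over an excursion is bounded. Indeed, the arc run contributes at most $\pi\sup|F|$ by (8). If there are more than a fixed number $R_0$ of straight bounces, they all lie so close to $B$ that $F$ vanishes on them.

To check the Hölder condition of (C2), put $\vartheta=\arccos p$. Take two points of $\hat M$ whose excursions visit the same pieces, at small distance $d$ in the coordinates $(q,\vartheta)$. By (8), $|\Delta\vartheta|\le Cm^{-2}$, so $m|\Delta\vartheta|\le C\sqrt d$. Corresponding bounces of the two arc runs are therefore within $C\sqrt d$ of each other. Since $m\rho\le\pi$, the two sums of $\rho F$ over the runs differ by $O(\sqrt d)$.

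The outgoing lines are also $O(\sqrt d)$ apart. At each of the at most $R_0$ straight bounces that matter, this gives $|\Delta\vartheta|+\min(\rho,\rho')|\Delta q|\le C\sqrt d$. So $\rho F$ again changes by $O(\sqrt d)$. Hence (9) applies to $\hat f$.

We need (9) for all $l\le2n$ at once. Let $L\in[2n,4n]$ be a power of $2$. Every partial sum uses at most one of the $2^i$ dyadic blocks of length $2^{-i}L$, for each $i$. If the sum exceeds $t$ in modulus, one such block exceeds $c2^{-i/4}t$. So the set $E_t\subset\hat M$ on which some partial sum exceeds $t$ satisfies
$$|E_t|\le C\sum_{i\ge0}2^i\exp(-c2^{i/2}t^2/n)\le Ce^{-ct^2/n}$$
for $t^2\ge n$. The final bound is trivial for $t^2<n$.

Let $x(z)$ be the first point of $\hat M$ on the forward orbit of $z$. Each excursion advances the clock by at least $1/2$. Hence $S^+F(z)$ differs by $O(1)$ from a partial sum of $\hat f$ that starts at $x(z)$ and has at most $2n$ terms.

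If $x(z)$ is not reached within $2j$ bounces, then $\rho(z)\le\pi/j$ or $|p(T^jz)|\le a/(2j)$. Therefore, for every $j\ge1$,
$$|\{z:x(z)\in E_t\}|\le(2j+1)|E_t|+C/j .$$
Optimizing in $j$ bounds this by $C|E_t|^{1/2}$, and (12) follows.

Now apply Proposition 3 with the weights (ii) and $G=1$. By the definition of the clock, $|S^-1-n|\le1$. So, for any Lipschitz $F$,
$$|\langle F\rangle_\nu|\le\frac{\langle|S^+F|\rangle_\nu+2\sup|F|}{n}+e_\nu,\qquad e_\nu\ge0,\quad\sum_We_\nu\le CK^{1-\eta}.\tag{13}$$

If $n\delta^2<1$, the theorem follows from $\#W\le CK$. Otherwise put $U=(|S^+F|/n-\delta/4)_+$. Since $\langle1\rangle_\nu\le2$, a state with $|\langle F\rangle_\nu|\ge\delta$ has $\langle U\rangle_\nu+e_\nu\ge\delta/4$. By Lemma 1 and (12),
$$\sum_W\langle U\rangle_\nu\le CK\int_{\delta/4}^\infty e^{-cnt^2}dt\le CK\delta\,e^{-c'n\delta^2}.$$
The number of such states is therefore at most $CKe^{-c'n\delta^2}+CK^{1-\eta}\sqrt n$, which is $O(K^{1-c\delta^2})$. The statement for $A_\nu$ follows from Proposition 2. ∎

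Integrating over $\delta$ shows that, for these observables, the factor $\log\log K$ in Theorem 1 can be removed.

### C. Families of Periodic Orbits

**Corollary 1.** *Let $\Gamma\subset\overline M$ be closed, of area zero and disjoint from $B$. For each $\delta\in(0,1)$ there are a neighbourhood $V$ of $\Gamma$ and $c>0$ such that only $O(K^{1-c})$ states of $W$ have $\int_VH_\nu\,dz\ge\delta$.*

*Proof.* Fix a Lipschitz $G\ge0$ that vanishes near $B$ and has $\langle G\rangle=1$. Choose a Lipschitz $F_0\ge0$ that equals $1$ on a neighbourhood $V$ of $\Gamma$, vanishes near $B$, and has $\langle F_0\rangle\le\delta/(4\sup G)$. Put $F=F_0-\langle F_0\rangle G$. The states in question have $\langle F\rangle_\nu\ge\delta/2$, and Theorem 2 applies. ∎

This covers any finite union of periodic orbits other than the vertical ones, including orbits through the junctions.

#### 1. Whispering Gallery Family

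This family accumulates on the grazing set $\rho=0$. There the exponent can be taken independent of the weight.

**Corollary 2.** *There are $C,\eta>0$, depending only on the stadium, with the following property. For each fixed $0<\rho_0<1/8$, all but $O(K^{1-\eta})$ states of $W$ satisfy*
$$\int_{\rho<\rho_0}H_\nu\,dz\le\frac C{\log(1/\rho_0)}.$$

*Proof.* Take a Lipschitz $F$ with $0\le F\le1$, equal to $1$ for $\rho\le\rho_0$ and to $0$ for $\rho\ge2\rho_0$. By (8), an arc run on which $F\ne0$ has length at least $1/(4\rho_0)$. A good segment meets at most $\log\Lambda/\log(1/(4\rho_0))$ such runs, and each contributes at most $\pi$ to $S^+F$. Its straight bounces contribute at most $2\rho_0N$. So $S^+F/n\le C/\log(1/\rho_0)$ on $\mathcal G$. Conclude with (13), (11), Lemma 1 and Markov's inequality. ∎

#### 2. Bouncing Ball Family

By Theorem 1, only $O(K\log\log K/\log K)$ states of $W$ keep a fixed weight in a sufficiently small neighbourhood of $B$.

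Theorem 2 shows that $B$ is the only possible obstruction to a power saving. Consider any set of states whose counting function is not $O(K^{2-c})$ for any $c>0$. Apply the theorem to a countable dense family of observables and take a diagonal sequence. The set then contains a sequence along which $H_\nu\,dz$ converges, on $\overline M\setminus B$, to a multiple of the classical measure $\rho\,dz$.

#### 3. Individual Periodic Orbits

The scar intensity probes an orbit at the scale $k^{-1/2}$. At that scale no exceptional set of states is needed.

**Theorem 3.** *Let $\gamma$ be a periodic orbit that avoids the junctions. For every eigenstate with $k_\nu$ large, and every choice of the phases $f_j$,*
$$S(\nu,\gamma)\le\frac{C_\gamma}{\log k_\nu}.$$

The proof uses the decay of wave packet recurrences that underlies Heller's argument [1]. Logarithmic gains from non-recurrence on smooth manifolds are obtained in [22].

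*Proof.* The function $\mathbf r\cdot\mathbf n$ is Lipschitz, and packets at distinct points are asymptotically orthogonal. By (1), it suffices to show that $|(\phi,g_z^{b_0})|^2\le C/\log k$ for each $z\in\gamma$.

Any shape $b_-$ is obtained in Lemma 2 by taking $X_-=0$ and $\beta=\rho_-^2/(b_-+i\kappa_-\rho_-)$. So we can iterate (7) along $\gamma$. After $j$ periods we return to $z$ with a shape $b_j$, the image of $b_0$ under the $j$-th power of the monodromy matrix. The conditions on $\beta$ hold for $j\le I=\lfloor c\log k\rfloor$, and in this range
$$|(\phi,g_z^{b_j})|=|(\phi,g_z^{b_0})|+O(k^{-1/4}).$$

Up to a negligible term,
$$|(g_z^b,g_z^{b'})|=\frac{(4\operatorname{Re}b\operatorname{Re}b')^{1/4}}{|b+\bar b'|^{1/2}}=\cosh(d/2)^{-1/2},$$
where $d$ is the hyperbolic distance between $b$ and $b'$ in the right half-plane.

Suppose $\gamma$ meets an arc. In the variables $(J,-\alpha)$, the linearization of (10) is a product of upper and lower shears with positive entries. So the monodromy is hyperbolic, with an eigenvalue of modulus $e^\lambda>1$. It acts on the half-plane as an isometry of translation length $2\lambda$. The overlaps of the packets $g_z^{b_j}$ and $g_z^{b_l}$ are therefore at most $\cosh(\lambda|j-l|)^{-1/2}$, and their Gram matrix has bounded norm. It follows that
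$$I\,|(\phi,g_z^{b_0})|^2\le C\|\phi\|^2+o(1),$$
which is the claim.

If $\gamma$ is a vertical orbit, then $1/b_j=1/b_0+4ij$, and we may take $I=\lfloor\Lambda^{1/2}\rfloor$. The overlaps are $O(|j-l|^{-1/2})$, so the Gram matrix has norm $O(\sqrt I)$. This gives the stronger bound $O(I^{-1/2})$. ∎

## IV. Conclusions

The rarity of scars observed in [2] holds in quantitative form for every stadium. The number of states with a macroscopic scar on an unstable orbit, or in the whispering gallery limit, is smaller than the Weyl count by a power of the wave number. The quantum variance decays at least as fast as $\log\log K/\log K$. The scar intensity on a fixed orbit that avoids the junctions tends to zero along the whole spectrum.

Several questions remain open. Our exponents are small and not optimal. The variance bound is far from the algebraic rates suggested by [13], as are the bounds of [9, 10] for smooth systems. We do not exclude a sparse sequence of states with a macroscopic scar on an unstable orbit, and we do not obtain a power saving for the number of bouncing ball states.
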